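# Parity sheaves exist on nilpotent cones and graded Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the existence problem for parity sheaves on the nilpotent cone of a complex reductive group, left open by Juteau, Mautner and Williamson. Whenever their theory applies, every irreducible equivariant local system on every orbit extends to a parity sheaf. The same holds for $\mathbb Z$-graded and cyclically graded Lie algebras, including symmetric pairs. We deduce Chatterjee's conjecture on parabolic induction, Mautner's cleanness conjecture, and a modular Lusztig–Yun block decomposition. The argument is uniform in the root system.

## 1. Introduction

### 1.1. The problem

Let $G$ be a connected complex reductive group with Lie algebra $\mathfrak g$ and nilpotent cone $\mathcal N$. We consider two kinds of representations $(H,V)$.

* A **graded pair** is given by a cocharacter $\chi$ of $G$ and an integer $n>0$. Here $H=G^\chi$, and $V$ is the weight $n$ space of $\chi$ in $\mathfrak g$.
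* A **cyclic pair** is given by an automorphism $\theta$ of $G$ with $\theta^m=1$ and a primitive $m$-th root of unity $\zeta$. Here $H=(G^\theta)^\circ$, and $V$ is the $\zeta$-eigenspace of $\theta$ in $\mathfrak g$.

In both cases $H$ has finitely many orbits on $X=V\cap\mathcal N$. For graded pairs, $X=V$. The cyclic case $m=1$ is the action of $G$ on $\mathcal N$, and $m=2$ gives the nilpotent cones of symmetric pairs.

Let $k$ be a field of characteristic $\ell>0$. All local systems below are equivariant. The theory of parity sheaves [JMW] rests on the following assumption.

> **(P)** $\mathsf H^{\rm odd}_H(\mathcal O,L)=0$ for every orbit $\mathcal O\subset X$ and every $k$-local system $L$ on $\mathcal O$.

It holds for all but finitely many $\ell$. A prime is *rather good* if it is good for $G$ and does not divide $|\pi_0Z(G)|$. It is *pretty good* [He] if moreover $\pi_1(G)$ has no $\ell$-torsion. For $X=\mathcal N$, condition (P) holds at every pretty good prime ([JMW, §4.3], [Ch, §2]). By Lemma 2.1 it then holds for all graded pairs of $G$.

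A complex in $D^b_H(X,k)$ is *even* if its $*$- and $!$-restrictions to all orbits have no odd cohomology. A *parity complex* is a direct sum of shifts of even complexes. By [JMW, Thm. 2.12], an indecomposable parity complex has support $\overline{\mathcal O}$ for some orbit $\mathcal O$. It restricts on $\mathcal O$ to a shift of an irreducible local system $L$, and this restriction determines it. The one extending $L[\dim\mathcal O]$, **if it exists**, is the parity sheaf $\mathcal E(\mathcal O,L)$.

### 1.2. Previous results

* In characteristic $0$, the parity sheaves are the IC sheaves, by the odd vanishing theorems of Lusztig [L86, L95] and Lusztig–Yun [LY2]. This gives existence for sufficiently large $\ell$, with no explicit bound.
* On $\mathcal N$, [JMW, §4.3] proves existence for $GL_n$ and for certain pairs in other types. These include constant local systems in classical types, by Fresse's affine pavings [Fr]. Xue [Xu] obtained related pavings in types $G_2$, $F_4$ and $E_6$.
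* Maksimau [Ma] treated Dynkin quivers, which covers the graded pairs of $GL_n$.
* Chatterjee [Ch] proved existence for general graded pairs, assuming two conjectures. One is Mautner's cleanness conjecture. The other, stated at the end of [Ch, §2], says that parabolic induction takes modular reductions of cuspidal sheaves on nilpotent cones to parity complexes.
* Achar, Henderson, Juteau and Riche [AHJR, Thm. 1.3] proved Mautner's conjecture when $\ell\nmid|W|$, and in types $A$, $B_4$, $C_3$, $D_5$ and the exceptional types. It is recorded as open in types $B$, $C$, $D$ in [AC].

### 1.3. New results

**Theorem A.** *Let $(H,V)$ be a graded or cyclic pair, and let $k$ satisfy* (P).

1. *The parity sheaf $\mathcal E(\mathcal O,L)$ exists for every orbit $\mathcal O\subset X$ and every irreducible local system $L$ on it.*
2. *Parabolic and spiral induction and restriction take even complexes to even complexes. These are the functors $\operatorname{Ind}_\lambda$ and $\operatorname{Res}_\lambda$ of §2 with $c\ge0$.*

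*In particular, this holds on the nilpotent cone of every $G$ in every pretty good characteristic.*

**Theorem B** (Mautner's conjecture, [AHJR, Conj. 1.2]). *Let $\ell$ be rather good for $G$. Let $(\mathcal C,\mathcal F)$ be a cuspidal pair on $\mathcal N$ in characteristic $0$, let $\mathcal F_k$ be its modular reduction, and let $j:\mathcal C\to\mathcal N$ be the inclusion. Then $j_!\mathcal F_k\cong j_*\mathcal F_k$.*

Section 7 also proves Chatterjee's conjecture, the evenness of Jacobson–Morozov resolutions in good characteristic, and a block decomposition of $D^b_H(X,k)$.

### 1.4. Method

The starting point is an idea of Achar and Chatterjee [AC], who constructed parity sheaves for classical groups acting on Grassmannians. To reach nontrivial local systems, they replace resolutions and finite covers by proper maps whose generic fibres are *disjoint unions of flag varieties*. The local systems then appear in $\mathcal H^0$ of the direct image. We construct such maps for graded Lie algebras in §3. The paper [AC] mentions Mautner's conjecture as motivation, but does not consider the existence problem solved here.

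In [AC], evenness is proved by paving all the fibres. We instead derive it from the evenness of a global Ext algebra. Induction handles every orbit except possibly the open one. There, odd classes are excluded by comparing the ranks of stabilizers (Proposition 6.1). This step is in the spirit of Atiyah–Bott [AB], Kirwan [Ki] and Duflot [Du]. It does not require any weights to be invertible modulo $\ell$.

The induction functors and the use of graded $\mathfrak{sl}_2$-triples come from [L95, LY1]. The results we use from characteristic $0$ are stated in §5.

## 2. Induction and restriction

### 2.1. Coefficients

Put $A_x=\pi_0(H_x)$. Condition (P) is equivalent to
$$\ell\nmid|A_x|\quad\text{and}\quad \mathsf H^{\rm odd}(BH_x^\circ,k)=0\qquad\text{for all }x\in X. \tag{2.1}$$
Indeed, (P) makes $k[A_x]$ semisimple, and for the regular representation it gives the second condition. Conversely, if $\ell\nmid|A_x|$, then
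$$\mathsf H^\bullet_H(Hx,L)=(\mathsf H^\bullet(BH_x^\circ)\otimes L_x)^{A_x}.\tag{2.2}$$
Under (P), a complex on one orbit with no odd cohomology is the direct sum of its shifted cohomology sheaves.

We assume (P) throughout. We also assume that $k$ is *large*: it is perfect and contains the $|A_x|$-th roots of unity for all $x$. This assumption is removed from Theorem A in §7.1.

Let $\mathbb O$ be the ring of Witt vectors of $k$, and let $\mathbb K$ be its fraction field. For every subgroup of any $A_x$, modular reduction is a bijection between irreducible representations over $\mathbb K$ and over $k$, and these are absolutely irreducible. Unless specified otherwise, coefficients may be either $k$ or $\mathbb K$. Condition (P) is automatic over $\mathbb K$.

We write $D_H(-)$ for the bounded constructible equivariant derived category. All functors are derived. We use [Ac] for the standard formalism.

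### 2.2. The functors

A *cocharacter of the pair* $(H,V)$ is a pair $\lambda=(\lambda_0,c)$, where $\lambda_0:\mathbb G_m\to H$ and $c\in\mathbb Z$. It acts on $H$ by conjugation through $\lambda_0$, and on $V$ by $t^{-c}\lambda_0(t)$. Cocharacters of $H$ are the case $c=0$.

Let $H^\lambda$ and $V^\lambda$ be the fixed points, and let $P_\lambda=H^\lambda U_\lambda$ be the associated parabolic subgroup of $H$. Let $V^{\lambda\ge0}$ and $V^{\lambda>0}$ be the sums of the nonnegative and the positive weight spaces. Put $d_\lambda=\dim V^{\lambda>0}$. We have maps
$$\pi:V^{\lambda\ge0}\to V^\lambda,\qquad p:H\times^{P_\lambda}V^{\lambda\ge0}\to V,$$
and $p$ is proper. Since $U_\lambda$ is unipotent and acts trivially on the quotient $V^\lambda$, we identify $D_{P_\lambda}(V^\lambda)$ with $D_{H^\lambda}(V^\lambda)$. Define
$$\operatorname{Ind}_\lambda K=p_*\widetilde K,\qquad \operatorname{Res}_\lambda F=\pi_!(F|_{V^{\lambda\ge0}}),$$
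where $\widetilde K$ corresponds to $\pi^*K$ under the induction equivalence. Call $\lambda$ **proper** if $(H^\lambda,V^\lambda)\ne(H,V)$. If $\lambda$ is not proper, both functors are the identity.

We use four standard facts.

* **Adjunction.** $\operatorname{Hom}^i(F,\operatorname{Ind}_\lambda K)=\operatorname{Hom}^{i-2d_\lambda}(\operatorname{Res}_\lambda F,K)$.
* **Duality.** $\operatorname{Ind}_\lambda$ commutes with Verdier duality $\mathbb D$ up to an even shift.
* **Transitivity.** If $\mu$ is a cocharacter of $(H^\lambda,V^\lambda)$, then $\operatorname{Ind}_\lambda\operatorname{Ind}_\mu\cong\operatorname{Ind}_{N\lambda+\mu}$ for $N\gg0$.
* **Braden's theorem** ([Br], [Ac, §2.10]). If $c=0$, the underlying complexes of $\mathbb D\operatorname{Res}_\lambda F$ and $\operatorname{Res}_{-\lambda}\mathbb DF$ are isomorphic.

For a graded pair, $(\lambda_0,c)$ and $(n\lambda_0-c\chi,0)$ define the same subgroups, subspaces and functors. So we may always take $c=0$ in this case. Then $(H^\lambda,V^\lambda)$ is a graded pair for the Levi subgroup $G^{\lambda_0}$.

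For a cyclic pair and $c=0$, the pair $(H^\lambda,V^\lambda)$ is a cyclic pair for $G^{\lambda_0}$. Both functors preserve nilpotent support. Up to even shifts they are the usual parabolic induction and restriction.

For a cyclic pair and $c>0$, the space $V^{\lambda\ge0}$ lies in $X$, and the functors are the spiral functors of [LY1]. In this case **$(H^\lambda,V^\lambda)$ is a graded pair**. To see this, choose a primitive $mc$-th root of unity $\xi$ with $\xi^c=\zeta$. Let $M$ be the identity component of the fixed group of $\theta^{-1}\circ\operatorname{Ad}\lambda_0(\xi)$. It is reductive, and
$$\operatorname{Lie}M=\bigoplus_{r\in\mathbb Z}\{y\in\mathfrak g:\ \theta y=\zeta^ry,\ \operatorname{Ad}\lambda_0(t)y=t^{rc}y\}.$$
The graded pair defined by $(M,\lambda_0,c)$ is $(H^\lambda,V^\lambda)$.

**Lemma 2.1.** *In each of these cases, $(H^\lambda,V^\lambda)$ satisfies* (P), *and $k$ is large for it.*

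*Proof.* Let $y\in X\cap V^\lambda$ and $J=H_y^\circ$. Since $\lambda_0$ scales $y$, it normalizes $J$. The fixed group $J^{\lambda_0}$ is connected, so $\pi_0((H^\lambda)_y)$ embeds in $A_y$.

The space $J/J^{\lambda_0}$ has the homotopy type of a partial flag variety. Thus the fibration $J/J^{\lambda_0}\to BJ^{\lambda_0}\to BJ$ has simply connected base, and neither base nor fibre has odd cohomology. The Serre spectral sequence gives (2.1). ∎

**Lemma 2.2** (Mackey filtration). *Suppose that $\lambda_0$ and $\mu_0$ take values in a common maximal torus of $H$. Then $\operatorname{Res}_\lambda\operatorname{Ind}_\mu K$ is an iterated extension of even shifts of the complexes*
$$\operatorname{Ind}_{w\mu}\operatorname{Res}_\lambda({}^wK),$$
*where $w$ runs over Weyl group representatives of $P_\lambda\backslash H/P_\mu$. Here restriction is taken in $(H^{w\mu},V^{w\mu})$, and induction in $(H^\lambda,V^\lambda)$.*

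*Proof.* By base change, $\operatorname{Res}_\lambda\operatorname{Ind}_\mu K$ is a $!$-direct image from
$$\{(gP_\mu,v):v\in V^{\lambda\ge0}\cap gV^{\mu\ge0}\}.$$
Stratify this variety by the $P_\lambda$-orbits in $H/P_\mu$.

Fix $w$, and put $\nu=w\mu$, $Q=P_\lambda\cap P_\nu$ and $\bar Q=H^\lambda\cap P_\nu$. Use two superscripts for conditions on the $\lambda$- and $\nu$-weights. The map from the stratum of $w$ to $V^\lambda$ factors as
$$P_\lambda\times^QV^{\ge,\ge}\xrightarrow{a}P_\lambda\times^QV^{0,\ge}\xrightarrow{b}H^\lambda\times^{\bar Q}V^{0,\ge}\to V^\lambda .$$
The complex on the stratum comes from the pullback of ${}^wK|_{V^{\ge,0}}$ to $V^{\ge,\ge}$. The map
$$V^{\ge,\ge}\to V^{\ge,0}\times_{V^{0,0}}V^{0,\ge}$$
is a $Q$-equivariant linear surjection. By base change, $a_!$ therefore takes our complex to an even shift of $b^*\widetilde{K'}$, where $K'=\operatorname{Res}_\lambda({}^wK)$.

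Finally, $b$ is a bundle whose fibre is the affine space $U_\lambda/(U_\lambda\cap P_\nu)$. Hence $b_!b^*$ is an even shift. ∎

## 3. Fibrations by unions of flag varieties

Call $\lambda$ **adapted** to $x\in X$ if

* $x\in V^\lambda$ and $\operatorname{Lie}(P_\lambda)\cdot x=V^{\lambda\ge0}$, and
* $H_x/(P_\lambda)_x$ is a finite disjoint union of partial flag varieties.

Part (b) of the next lemma is our version of the construction in [AC, §§4, 7].

**Lemma 3.1.** *Let $\lambda$ be adapted to $x$. Let $j:\mathcal O=Hx\to V$ and $j':\mathcal O'=H^\lambda x\to V^\lambda$ be the inclusions, and let $L$ be a local system on $\mathcal O$. Then $\mathcal O'$ is open in $V^\lambda$, and the following hold.*

*(a) $(\operatorname{Res}_\lambda F)_x\cong F_x[-2d_\lambda]$ for all $F\in D_H(V)$.*

*(b) Every $\operatorname{Ind}_\lambda K$ is supported on $\overline{\mathcal O}$. If $L|_{\mathcal O'}$ is a summand of $K|_{\mathcal O'}$, then $L$ is a summand of $(\operatorname{Ind}_\lambda K)|_{\mathcal O}$.*

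*(c) If $H_x\subset P_\lambda$, then $\operatorname{Ind}_\lambda j'_!(L|_{\mathcal O'})\cong j_!L$.*

*Proof.* Write $P=P_\lambda$ and $U=U_\lambda$. The map $\operatorname{Lie}H\to V$, $y\mapsto yx$, preserves $\lambda$-weights. So $\mathcal O'$ is open in $V^\lambda$, and $Ux$ is open in $x+V^{\lambda>0}$. Orbits of unipotent groups on affine varieties are closed. Hence $Ux=x+V^{\lambda>0}$ and $Px=\pi^{-1}(\mathcal O')$. The cohomology sheaves of $F$ are constant on the affine space $Ux$, which proves (a).

The variety $E^\circ=H\times^PPx=H/P_x$ is open and dense in $H\times^PV^{\lambda\ge0}$. Thus $p$ has image $\overline{\mathcal O}$. Its restriction $f:E^\circ\to\mathcal O$ is a fibration with fibre $H_x/P_x$, so $f$ is proper. It follows that $E^\circ$ is closed, as well as dense, in $p^{-1}(\mathcal O)$. Therefore $E^\circ=p^{-1}(\mathcal O)$.

We have $P_x=(H^\lambda)_x\ltimes U_x$, with $U_x$ connected. So the local system on $E^\circ$ induced by $L|_{\mathcal O'}$ is $f^*L$. This proves (c), where $f$ is an isomorphism.

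It also shows that, in (b), $f_*f^*L$ is a summand of $(\operatorname{Ind}_\lambda K)|_{\mathcal O}$. The fibres of $f$ have no odd cohomology, so $f_*f^*L$ is the sum of its shifted cohomology sheaves. The injection $L\to\mathcal H^0(f_*f^*L)$ splits by semisimplicity. This proves (b). ∎

Every $x\in X$ belongs to a homogeneous $\mathfrak{sl}_2$-triple whose semisimple element lies in $\operatorname{Lie}H$ ([L95, 3.3], [LY1, 2.3]). Let $h:\mathbb G_m\to H$ be the corresponding cocharacter, and put
$$\lambda_x=(h,2).$$
By $\mathfrak{sl}_2$-theory, $[\mathfrak g^{h\ge0},x]=\mathfrak g^{h\ge2}$, and $G_x$ lies in the parabolic subgroup defined by $h$. Taking homogeneous components shows that **$\lambda_x$ is adapted to $x$, with $H_x\subset P_{\lambda_x}$**.

Now let $(H,V)$ be a graded pair. Let $Z$ be the largest central torus of $H$ that acts trivially on $V$. A cocharacter of $H$ is proper exactly when it does not take values in $Z$. Call $x$ **distinguished** if no proper cocharacter fixes it. Equivalently, $Z$ is a maximal torus of $H_x$.

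**Lemma 3.2.** *If $x$ is distinguished, then $Hx$ is open and $H_x^\circ=Z$. Otherwise, some proper cocharacter is adapted to $x$.*

*Proof.* If $\lambda_x$ is proper, then $x$ is not distinguished and we use $\lambda_x$.

Suppose that $\lambda_x$ is not proper. Then $Hx$ is open by Lemma 3.1. Moreover $H_x$ centralizes $h$, and hence the whole triple. So $H_x$ is the centralizer in $G$ of the reductive group generated by $\chi$ and the corresponding $SL_2$. In particular $H_x$ is reductive.

If $x$ is distinguished, then $H_x^\circ$ has the central maximal torus $Z$, so it equals $Z$. Otherwise, choose a proper cocharacter $\mu$ with values in $H_x$. From $\operatorname{Lie}(H)x=V$ we get $\operatorname{Lie}(P_\mu)x=V^{\mu\ge0}$. Also $P_\mu\cap H_x^\circ$ is parabolic in $H_x^\circ$. Hence $\mu$ is adapted to $x$. ∎

Let $x$ be distinguished. Since $Z$ is central, $A_x$ acts trivially on $\mathsf H^\bullet(BZ)$. For local systems $L,L'$ on $Hx$, formula (2.2) gives
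$$\operatorname{Hom}^\bullet(L,L')=\operatorname{Hom}_{A_x}(L_x,L'_x)\otimes\mathsf H^\bullet(BZ).\tag{3.1}$$

## 4. Cuspidal sheaves and Lusztig complexes

On a graded pair, a **cuspidal sheaf** is a sheaf $C=j_!L$, with $L$ an irreducible local system on an orbit, such that $\operatorname{Res}_\lambda C=0$ for all proper $\lambda$. The condition is imposed on the extension by zero, not on the IC extension.

**Lemma 4.1.** *If $C=j_!L$ is cuspidal, then its orbit is distinguished, $j_!L=j_*L$, and $j_!L^\vee$ is cuspidal.*

*Proof.* By Lemmas 3.1(a) and 3.2, a complex killed by all proper restrictions has zero stalk at every non-distinguished point. This applies to $C$. By Braden's theorem it also applies to $\mathbb DC$. Thus $\mathbb DC=j_!L^\vee[2\dim V]$, and all the assertions follow. ∎

On a graded or cyclic pair, a **Lusztig complex** is a complex $\operatorname{Ind}_\lambda C$, where $C$ is cuspidal on $(H^\lambda,V^\lambda)$. In the cyclic case we require $c>0$. Its **type** is the $H$-conjugacy class of $(H^\lambda,V^\lambda,C)$. It is *properly induced* if $\lambda$ is proper.

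By transitivity, induction with $c\geq 0$ takes Lusztig complexes to Lusztig complexes. By Lemma 4.1, the dual of a Lusztig complex is an even shift of one. Consequently:

> (∗) If all Lusztig complexes have even stalks along an orbit, then their $!$-restrictions to that orbit are even too.

**Lemma 4.2.** *Let $F$ and $F'$ be Lusztig complexes.*

*(a) For $c\ge0$, the complex $\operatorname{Res}_\lambda F$ is an iterated extension of even shifts of Lusztig complexes.*

*(b) $\operatorname{Hom}^{\rm odd}(F,F')=0$. If the types differ, then $\operatorname{Hom}^\bullet(F,F')=0$.*

*Proof.* Write $F=\operatorname{Ind}_\mu C$. After conjugating $\mu$, Lemma 2.2 applies. By cuspidality, the term indexed by $w$ vanishes unless $\lambda$ acts trivially on $(H^{w\mu},V^{w\mu})$. In that case the term is $\operatorname{Ind}_{w\mu}({}^wC)$. This proves (a).

Write $F'=\operatorname{Ind}_\lambda C'$. By adjunction, (b) reduces to the groups $\operatorname{Hom}^\bullet(\operatorname{Ind}_{w\mu}({}^wC),C')$ on $(H^\lambda,V^\lambda)$. If $w\mu$ is proper for this pair, the group vanishes by duality, adjunction and Lemma 4.1.

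Otherwise $(H^{w\mu},V^{w\mu})=(H^\lambda,V^\lambda)$, and the group is $\operatorname{Hom}^\bullet({}^wC,C')$. By (3.1) it is concentrated in even degrees, and it vanishes unless ${}^wC\cong C'$. ∎

We say that an irreducible local system $L$ on $\mathcal O$ **occurs** in $F$ if it is a summand of some $\mathcal H^i(F|_{\mathcal O})$.

**Lemma 4.3.** *Let $\lambda$ be adapted to $x$, with $c>0$ in the cyclic case. Suppose that all Lusztig complexes on $(H^\lambda,V^\lambda)$ are even, and that every irreducible local system on $H^\lambda x$ occurs in one of them. Then:*

*(a) every Lusztig complex on $(H,V)$ has even stalk at $x$;*

*(b) every irreducible local system $L$ on $Hx$ occurs in a Lusztig complex supported on $\overline{Hx}$.*

*Proof.* Part (a) follows from Lemmas 3.1(a) and 4.2(a).

Even complexes split on orbits. So there is a finite sum $K$ of shifted Lusztig complexes such that $L|_{H^\lambda x}$ is a summand of $K|_{H^\lambda x}$. Part (b) now follows from Lemma 3.1(b) and transitivity. ∎

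**Lemma 4.4.** *On a distinguished orbit $\mathcal O$ of a graded pair, the restriction of a Lusztig complex is the direct sum of its shifted cohomology sheaves.*

*Proof.* The connected group $Z$ lies in every $H^\lambda$ and acts trivially on $V$. So a cuspidal sheaf on $V^\lambda$ is $H^\lambda/Z$-equivariant, and its induction comes from $D_{H/Z}(V)$. For $x\in\mathcal O$, the stabilizer in $H/Z$ is the finite group $A_x$, whose order is invertible. Hence every object of $D_{H/Z}(\mathcal O)$ splits. ∎

## 5. Input from characteristic zero

We use the following results of Lusztig. The coefficients are an algebraically closed field of characteristic $0$, and "cuspidal pair" has the meaning of [L84].

**(L1)** Let $(\mathcal C,\mathcal F)$ be a cuspidal pair of $G$. If $\mathfrak p$ is a proper parabolic subalgebra with nilradical $\mathfrak u$, then
$$\mathsf H^\bullet_c((y+\mathfrak u)\cap\mathcal C,\mathcal F)=0\quad\text{for all }y\in\mathfrak p.$$
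This is cuspidality together with cleanness in characteristic $0$ ([L86], [L88, §2]).

**(L2)** Let $(\mathcal C,\mathcal F)$ be a cuspidal pair of a Levi factor of a parabolic subgroup $\mathbf P\subset G$, and let $\mathfrak u$ be the nilradical of $\operatorname{Lie}\mathbf P$. For $x\in\mathcal N$, put
$$\mathcal P_x=\{g\mathbf P:\operatorname{Ad}(g^{-1})x\in\mathcal C+\mathfrak u\},$$
with the local system $\dot{\mathcal F}$ induced by $\mathcal F$. Then $\mathsf H_c^{\rm odd}(\mathcal P_x,\dot{\mathcal F})=0$ ([L86, 24.8], [L88, 8.6]).

**(L3)** On a graded pair, every simple equivariant perverse sheaf is, up to shift, a summand of some $\operatorname{Ind}_\mu j_!(\mathcal F|_{\mathcal O'})$. Here $\mu$ is a cocharacter of $H$, $\mathcal O'$ is the open orbit of $V^\mu$, and $(\mathcal C,\mathcal F)$ is a cuspidal pair of $G^\mu$ with $\mathcal O'\subset\mathcal C$ ([L95, 4.4, 7.5], recalled in [LY1, 1.2, 1.5]).

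We also need three standard observations.

First, if a nilpotent $G$-orbit $\mathcal C$ contains the open $H$-orbit of $V$, then $\mathcal C\cap V$ equals that orbit. Indeed, $[\mathfrak g,x]\cap V=[\operatorname{Lie}H,x]$ for $x\in V$. So all $H$-orbits in $\mathcal C\cap V$ are open, and hence closed, in it.

Second, equivariant local systems on nilpotent orbits are also equivariant for scaling by $t^2$.

Third, let $\mathcal F$ be an equivariant local system in characteristic $0$ on a $\mathbb G_m$-variety $Y$. The localization theorem gives
$$\mathsf H^\bullet_{c,\mathbb G_m}(Y,\mathcal F)[u^{-1}]\cong\mathsf H_c^\bullet(Y^{\mathbb G_m},\mathcal F)[u^{\pm1}],\qquad\deg u=2.$$
So if $\mathsf H^\bullet_c(Y,\mathcal F)$ vanishes in odd degrees, or in all degrees, the same is true on $Y^{\mathbb G_m}$.

**Lemma 5.1.** *On a graded pair, Lusztig complexes over $\mathbb K$ are even.*

*Proof.* Extend scalars to $\overline{\mathbb K}$, and let $F=\operatorname{Ind}_\lambda C$ with $c=0$. By Lemma 4.1, a shift of $C$ is simple and perverse. Apply (L3) to it. Adjunction and cuspidality show that the resulting $\mu$ is not proper for $(H^\lambda,V^\lambda)$.

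Replacing $\lambda$ by $N\lambda+\mu$ with $N\gg0$, we are reduced to $C=j_!(\mathcal F|_{\mathcal C\cap V^\lambda})$, where $(\mathcal C,\mathcal F)$ is a cuspidal pair of $G^\lambda$. Let $\mathbf P\subset G$ be the parabolic subgroup defined by $\lambda$. Then
$$\mathsf H^\bullet(F_x)=\mathsf H_c^\bullet(\mathcal P_x\cap(H/P_\lambda),\dot{\mathcal F}).$$
The cocharacter $2\chi$ acts on $(\mathcal P_x,\dot{\mathcal F})$, and $H/P_\lambda$ is a connected component of $(G/\mathbf P)^\chi$. So the displayed variety is open and closed in the fixed locus of $\mathcal P_x$. By (L2) and localization, $F_x$ is even. Now apply (∗). ∎

## 6. The graded case

The following proposition is the main step.

**Proposition 6.1.** *Let $j:\mathcal O\to V$ be the inclusion of a distinguished orbit of a graded pair. Let $F$ be a Lusztig complex whose $*$- and $!$-restrictions to all other orbits are even. Then no irreducible local system occurs in $j^*F$ in both an even and an odd degree.*

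*Proof.* Put $N=\operatorname{Hom}^{\rm odd}(j^*F,j^*F)$. By Lemma 4.4, it suffices to prove that $N=0$. That lemma and (3.1) also give
$$\sum_{i\le t}\dim N^i=O(t^{\dim Z})\qquad(t\to\infty).\tag{6.1}$$

Embed $H$ in some $GL_r$, and put $R=\mathsf H^\bullet(BGL_r)$. This polynomial ring is concentrated in even degrees. It acts on all the graded Hom spaces below, and all the maps below are $R$-linear.

*Step 1: $N$ embeds in a module attached to the boundary.* Let $i:V\smallsetminus\mathcal O\to V$ be the inclusion, and put $M=\operatorname{Hom}^\bullet(i^*F,i^!F)$. There is an exact sequence
$$\operatorname{Hom}^a(F,F)\to\operatorname{Hom}^a(j^*F,j^*F)\to M^{a+1}.$$
For odd $a$, the first term vanishes by Lemma 4.2(b). Hence $N$ embeds in $M$.

*Step 2: a filtration of $M$.* Number the boundary orbits $\mathcal O_1,\dots,\mathcal O_q$ so that each initial union is closed. Let $j_s$ be the inclusion of $\mathcal O_s$, and let $i_s$ be the inclusion of $\mathcal O_1\cup\dots\cup\mathcal O_s$. Put
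$$M_s=\operatorname{Hom}^\bullet(i_s^*F,i_s^!F),\qquad Q_s=\operatorname{Hom}^\bullet(j_s^*F,j_s^!F).$$
By hypothesis, $Q_s$ is a finite sum of even shifts of modules $\mathsf H^\bullet_H(\mathcal O_s,L)$. It is therefore even, by (P). By induction on $s$, the long exact sequences break into short exact sequences
$$0\to M_{s-1}\to M_s\to Q_s\to0 .$$

*Step 3: each nonzero homogeneous element of $Q_s$ generates a large module.* Let $y\in\mathcal O_s$, and let $S$ be a maximal torus of $H_y^\circ$. Since $y$ is not distinguished,
$$\dim S>\dim Z.$$
The Serre spectral sequence of $H_y^\circ/S\to BS\to BH_y^\circ$ degenerates by (2.1). Thus $\mathsf H^\bullet(BH_y^\circ)$ injects into $\mathsf H^\bullet(BS)$. By (2.2), $Q_s$ embeds in a free $\mathsf H^\bullet(BS)$-module.

The ring $\mathsf H^\bullet(BS)$ is a polynomial ring in $\dim S$ variables. It is finite over $R$. Indeed, it is a quotient of $\mathsf H^\bullet(BT)$ for a maximal torus $T\supset S$ of $GL_r$, and $R$ is the ring of symmetric polynomials in $\mathsf H^\bullet(BT)$.

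Since $\mathsf H^\bullet(BS)$ is a domain, every nonzero homogeneous $b\in Q_s$ generates an $R$-module isomorphic, up to shift, to the image of $R$ in $\mathsf H^\bullet(BS)$. Consequently $\sum_{i\le t}\dim(Rb)^i$ grows like $t^{\dim S}$.

*Step 4.* Suppose that $a\in N$ is nonzero and homogeneous. Choose the least $s$ such that its image in $M$ lies in $M_s$. Its image $b\in Q_s$ is nonzero, and $Rb$ is a quotient of $Ra\subset N$. Step 3 now contradicts (6.1). ∎

**Theorem 6.2.** *For a graded pair, the following hold over both $k$ and $\mathbb K$.*

*(a) Every Lusztig complex is even.*

*(b) Every irreducible local system on an orbit $\mathcal O$ occurs in a Lusztig complex supported on $\overline{\mathcal O}$.*

*(c) Lusztig complexes generate $D_H(V)$ under shifts, cones and direct summands.*

*(d) If $L_k$ is the reduction of an irreducible local system $L_{\mathbb K}$, then $j_!L_k$ is cuspidal if and only if $j_!L_{\mathbb K}$ is cuspidal.*

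*Proof.* First, (a) and (b) imply (c). Let $F$ be as in (b) for $(\mathcal O,L)$. By (a), a shift of $j_!L$ is a summand of $j_!j^*F$. The cone of $j_!j^*F\to F$ is supported on smaller orbits. By induction on $\dim\mathcal O$, all the $j_!L$ lie in the subcategory generated by Lusztig complexes. These objects generate $D_H(V)$.

We prove the rest by induction on $\dim H+\dim V$. By Lemma 2.1, we may assume the theorem for $(H^\lambda,V^\lambda)$ whenever $\lambda$ is proper.

Lemmas 3.2 and 4.3, together with (∗), prove (a) and (b) along every non-distinguished orbit. Such an orbit carries no cuspidal sheaf, so (d) holds there too. It remains to treat a distinguished orbit $\mathcal O=Hx$, which is open.

*Proof of (a).* Over $\mathbb K$, use Lemma 5.1. Let $F_k=\operatorname{Ind}_\lambda C_k$ be a Lusztig complex over $k$. If $\lambda$ is not proper, its stalks lie in degree $0$. So assume that $\lambda$ is proper.

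Write $C_k=j'_!L'_k$, lift $L'_k$ to an $\mathbb O$-free local system $L'_{\mathbb O}$, and put $F_{\mathbb O}=\operatorname{Ind}_\lambda j'_!L'_{\mathbb O}$. Then $F_k=k\otimes^L_{\mathbb O}F_{\mathbb O}$. By (d) for the smaller pair, $F_{\mathbb K}=\mathbb K\otimes F_{\mathbb O}$ is a Lusztig complex.

Let $\rho$ be a lattice in an irreducible representation of $A_x$. It is a projective $\mathbb O[A_x]$-module. Consider the finitely generated $\mathbb O$-module
$$\operatorname{Hom}_{A_x}(\rho,\mathcal H^i_xF_{\mathbb O}).$$
Let $r_i$ be its rank, and let $t_i$ be the number of its cyclic torsion summands. The multiplicity of $\rho$ in $\mathcal H^i_xF_{\mathbb K}$ is $r_i$. By the universal coefficient theorem, its multiplicity in $\mathcal H^i_xF_k$ is $r_i+t_i+t_{i+1}$.

If some $t_i$ were nonzero, $\rho$ would occur over $k$ in two consecutive degrees. Proposition 6.1 excludes this. Therefore
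$$\text{the graded multiplicities in }F_k|_{\mathcal O}\text{ and }F_{\mathbb K}|_{\mathcal O}\text{ agree.}\tag{6.2}$$
By Lemma 5.1, the stalk of $F_k$ at $x$ is even. Now (∗) proves (a).

*Proof of (b) and (d).* We claim that, over either field,
$$j_!L\text{ is cuspidal}\iff L\text{ occurs in no properly induced Lusztig complex.}\tag{6.3}$$
Let $\lambda$ be proper. By adjunction and (c) for the smaller pair, $\operatorname{Res}_\lambda j_!L=0$ if and only if
$$\operatorname{Hom}^\bullet(j_!L,\operatorname{Ind}_\lambda F')=0$$
for every Lusztig complex $F'$ on $V^\lambda$. As $\lambda$ and $F'$ vary, $F=\operatorname{Ind}_\lambda F'$ runs over exactly the properly induced Lusztig complexes. By Lemma 4.4 and (3.1), the space $\operatorname{Hom}^\bullet(j_!L,F)=\operatorname{Hom}^\bullet(L,j^*F)$ vanishes exactly when $L$ does not occur in $F$. This proves (6.3).

A cuspidal sheaf is itself a Lusztig complex, so (6.3) gives (b). By (d) for smaller pairs, the properly induced Lusztig complexes over the two fields correspond under reduction. Thus (6.2) and (6.3) give (d). ∎

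## 7. The main theorems and their consequences

### 7.1. Proof of Theorem A

First let $k$ be large. For a cyclic pair and $x\in X$, the cocharacter $\lambda_x$ is adapted to $x$, and its fixed pair is graded. Theorem 6.2 supplies the hypotheses of Lemma 4.3. Together with (∗), this proves statements (a) and (b) of Theorem 6.2 on $X$ for cyclic pairs as well. Statement (c) for $D_H(X)$ follows as before.

Now let the pair be of either kind, and fix $(\mathcal O,L)$. There is an even Lusztig complex supported on $\overline{\mathcal O}$ in which $L$ occurs. Choose an indecomposable summand in which $L$ occurs. By [JMW, Thm. 2.12], it is a shift of $\mathcal E(\mathcal O,L)$. This proves (1).

By uniqueness, every even complex is a direct sum of even shifts of summands of Lusztig complexes. Transitivity now proves (2) for induction. For restriction, use Lemma 4.2(a) and the fact that extensions of even complexes are even.

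Finally, let $k$ be arbitrary, and choose a large finite field $k_1$ of characteristic $\ell$. The $k[A_x]$-module $k\otimes_{\mathbb F_\ell}k_1[A_x]$ is free. So every irreducible $k$-local system $L$ is a summand of $k\otimes_{\mathbb F_\ell}L_1$ for some irreducible $k_1$-local system $L_1$. Then $\mathcal E(\mathcal O,L)$ exists as a summand of the parity complex $k\otimes_{\mathbb F_\ell}\mathcal E(\mathcal O,L_1)$. The functors commute with this change of coefficients, so (2) follows too. ∎

### 7.2. Proof of Theorem B

Choose a central extension of $G$ by a torus such that the extension has simply connected derived group. This changes neither the nilpotent orbits, nor the component groups of their stabilizers, nor $\pi_0Z(G)$. We may therefore assume that $\ell$ is pretty good, so that (P) holds. We may also assume that $k$ is large.

Let $x\in\mathcal C$ and $\lambda_x=(h,2)$. The fixed pair is $(G^h,\mathfrak g_2)$, where $\mathfrak g_2$ is the weight $2$ space of $h$. Its open orbit is $\mathcal O'=\mathcal C\cap\mathfrak g_2$. We claim that $C_{\mathbb K}=j'_!(\mathcal F|_{\mathcal O'})$ is cuspidal in the sense of §4.

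Let $\mu$ be a proper cocharacter of $G^h$. It is not central in $G$, so $\mathfrak u=\mathfrak g^{\mu>0}$ is the nilradical of a proper parabolic subalgebra. For $y\in\mathfrak g_2^\mu$ we have
$$\mathsf H^\bullet((\operatorname{Res}_\mu C_{\mathbb K})_y)=\mathsf H_c^\bullet\big((y+(\mathfrak u\cap\mathfrak g_2))\cap\mathcal C,\mathcal F\big).$$
The variety on the right is the fixed locus of $t\mapsto t^{-2}\operatorname{Ad}h(t)$ on $(y+\mathfrak u)\cap\mathcal C$. Its cohomology vanishes by (L1) and localization. This proves the claim.

By Theorem 6.2(d), the reduction $C_k$ is cuspidal. By Lemma 4.1, it is dual, up to shift, to $C_k^\vee=j'_!(\mathcal F_k^\vee|_{\mathcal O'})$. Lemma 3.1(c) gives
$$j_!\mathcal F_k=\operatorname{Ind}_{\lambda_x}C_k,\qquad j_!\mathcal F_k^\vee=\operatorname{Ind}_{\lambda_x}C_k^\vee .$$
These two complexes are therefore dual up to shift. The dual of the second is a shift of $j_*\mathcal F_k$. Hence $j_*\mathcal F_k$ has zero stalks outside $\mathcal C$. ∎

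### 7.3. Further consequences

**Corollary 7.1** (Chatterjee's conjecture). *Let $\ell$ be pretty good for $G$. If $(\mathcal C,\mathcal F_k)$ is the reduction of a cuspidal pair of a Levi subgroup, then the parabolic induction of $\mathrm{IC}(\mathcal C,\mathcal F_k)$ is a parity complex.*

*Proof.* The prime $\ell$ is rather good for the Levi subgroup. By Theorem B, the IC sheaf is clean, and hence parity. Apply Theorem A(2). ∎

In particular, the conditional results of [Ch] and [AHJR, Thm. 1.6] now hold unconditionally.

**Corollary 7.2.** *Let $\ell$ be good for $G$. Every fibre of every Jacobson–Morozov resolution $G\times^{P_h}\mathfrak g^{h\ge2}\to\overline{Gx}$ has $\mathbb Z_\ell$-cohomology that is free and concentrated in even degrees.*

*Proof.* The resolution depends only on the root system and the orbit. So we may take $G$ to be a product of general linear groups and simply connected simple groups not of type $A$. Then $\ell$ is pretty good.

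The direct image of the constant sheaf is $\operatorname{Ind}_{\lambda_x}$ of the constant sheaf on $\mathfrak g_2$. By Theorem A(2), it is even over $\mathbb F_\ell$. The universal coefficient theorem finishes the proof. ∎

The last result is a modular analogue of the block decompositions of Rider–Russell [RR] and Lusztig–Yun [LY1, Thm. 0.6].

**Corollary 7.3.** *Let $(H,V)$ be a graded or cyclic pair, and let $k$ be large and satisfy* (P). *Let $D_{\mathfrak c}$ be the thick subcategory generated by the Lusztig complexes of type $\mathfrak c$. Then*
$$D^b_H(X,k)=\bigoplus_{\mathfrak c}D_{\mathfrak c}.$$
*The set of types, and the resulting partition of the pairs $(\mathcal O,L)$, are the same as over $\mathbb K$.*

*Proof.* The subcategories are mutually orthogonal by Lemma 4.2(b), and they generate by §7.1. The types over the two fields correspond by Theorem 6.2(d).

The indecomposable objects $j_!L$, $\mathrm{IC}(\mathcal O,L)$ and $\mathcal E(\mathcal O,L)$ lie in the same summand, since a shift of the first maps nontrivially to the other two. This summand is given by the type of any Lusztig complex supported on $\overline{\mathcal O}$ in which $L$ occurs.

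The integral form of a Lusztig complex has torsion-free stalks, because its reduction is even. So supports and occurrences are the same over $k$ and over $\mathbb K$. ∎
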